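\documentclass[12pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\epsilon}
\newcommand{\ol}{\overline}
\newcommand{\e}{\mathbf e}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[An inverse problem for minimal submanifolds]{An inverse problem for minimal submanifolds with partial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study a non-degenerate minimal submanifold $\Sigma$ of any dimension $n\geq2$ and any codimension in a smooth Riemannian manifold. We show that the Dirichlet-to-Neumann map of the minimal surface equation, measured on an arbitrary open piece of $\p\Sigma$, determines $\Sigma$ and the ambient metric in a neighborhood of its interior, up to isometry. The areas of the corresponding minimal submanifolds determine the same information. No topological, foliation or analyticity condition is imposed, and the metric need not be known on the boundary.

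The proof includes a solution of the partial data Calder\'on problem for systems of Laplace type with arbitrary lower order terms. This part extends a continuation method introduced in two recent preprints of OpenAI.
\end{abstract}
\maketitle
\tableofcontents

\section{Minimal surface equation in general dimension and codimension}

Let $\Sigma$ be a compact connected submanifold with nonempty boundary, lying in the interior of a Riemannian manifold $(N,\ol g)$. We write $n\geq2$ for its dimension, $m\geq1$ for its codimension, $g$ for its metric and $\Sigma^\circ$ for its interior. All objects are $C^\infty$. Assume that $\Sigma$ is minimal, that is, its mean curvature vector vanishes.

We use Fermi coordinates: the normal exponential map pulls $\ol g$ back to a neighborhood of the zero section of the normal bundle $E$. For a two-sided hypersurface this gives
\[
 \ol g=ds^2+g_{ab}(x,s)dx^adx^b .
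\]
If $H(u)$ is the mean curvature vector of the graph of a section $u$ of $E$, the Dirichlet problem for the minimal surface equation reads
\begin{equation}\label{eq:mse}
 H(u)=0\ \text{ on }\Sigma,\qquad u|_{\p\Sigma}=f .
\end{equation}
We call $\Sigma$ \emph{non-degenerate} if $0$ is not a Dirichlet eigenvalue of its Jacobi operator. In that case small $f$ give a unique small solution $u^f$.

Fix a nonempty open set $\Gamma\subset\p\Sigma$ and $0<\alpha<1$, and put
\[
 U_\delta=\{f\in C_c^\infty(\Gamma;E):\norm f_{C^{2,\alpha}}<\delta\}.
\]
The partial Dirichlet-to-Neumann map (DN map) and the area function are
\[
 \Lambda f=\nabla^\perp_\nu u^f|_\Gamma,\qquad
 \mathcal A(f)=\operatorname{Vol}(\operatorname{graph}u^f),\qquad f\in U_\delta .
\]
Here $\nu$ is the outer unit normal of $\p\Sigma$ in $\Sigma$. One may equally use any transversal vector depending smoothly on $(x,f(x))$, such as the one used in \cite{CLLT23}.

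Two such submanifolds \emph{share} $\Gamma$ if $\Gamma$ is identified with an open subset of each boundary, and the two normal bundles are identified isometrically over $\Gamma$. The rest of the boundaries need not be related. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Sigma_\beta\subset(N_\beta,\ol g_\beta)$, $\beta=1,2$, be non-degenerate minimal submanifolds of dimension $n\geq2$ and codimension $m\geq1$ which share $\Gamma$. Assume that for some $\delta>0$ either $\Lambda_1=\Lambda_2$ on $U_\delta$, or $\mathcal A_1-\mathcal A_2$ is constant on $U_\delta$.

Then there are an isometry $F:(\Sigma_1,g_1)\to(\Sigma_2,g_2)$ and a vector bundle isometry $\Phi:E_1\to E_2$ covering $F$, both equal to the identity over $\Gamma$, such that
\[
 \Phi^*\ol g_2=\ol g_1\quad\text{in a neighborhood of }\Sigma_1^\circ\cup\Gamma\text{ in }E_1 .
\]
\end{theorem}

In particular, the second fundamental form and the normal connection are determined. For two-sided hypersurfaces with $\Gamma=\p\Sigma_1$ the conclusion is
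\[
 F^*g_2(\,\cdot\,,s)=g_1(\,\cdot\,,s)\quad\text{for all small }|s| .
\]
The main theorem of C\^arstea, Lassas, Liimatainen and Tzou \cite{CLLT23} gives this identity to first order at $s=0$. It assumes that $n=2$, that the surfaces are planar domains, and that boundary jets of the metrics agree.

With partial data one cannot recover a tube of fixed width. Indeed, the measured graphs lie in the set $|s|\leq C\delta\operatorname{dist}(x,\p\Sigma\setminus\Gamma)$, and the metric outside this set does not affect the data.

The neighborhoods in Theorem \ref{thm:main} can be glued along a foliation.

\begin{corollary}[Exterior problem with partial data]\label{cor:ext}
Let $(N_1,\ol g_1)$ and $(N_2,\ol g_2)$ have a common open subset $\mathcal O$ on which the metrics agree. Let $I\subset\R^m$ be open, and let $\Sigma_\beta\times I\to N_\beta$ be embeddings whose leaves $\Sigma_\beta^t$, $t\in I$, are non-degenerate minimal submanifolds as above. Assume for every $t$ that $\Sigma^t_1\cap\mathcal O=\Sigma^t_2\cap\mathcal O$, that $\Gamma^t=\p\Sigma_1^t\cap\mathcal O$ is nonempty, and that the area functions of $\Sigma_1^t$ and $\Sigma_2^t$ agree on small data supported in $\Gamma^t$. Then the open sets $\bigcup_t(\Sigma^t_\beta)^\circ\subset N_\beta$ are isometric by a map that preserves the leaves.
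\end{corollary}

The proof rests on a linear theorem. An operator $P$ on a real vector bundle is \emph{of Laplace type} if locally
\[
 P=g^{jk}\p_j\p_k+B^j\p_j+C,
\]
where $g$ is a Riemannian metric and $B^j,C$ are arbitrary smooth matrices. Repeated indices are summed. If the Dirichlet problem is uniquely solvable, we let $v^f$ solve $Pv^f=0$ with boundary value $f\in C_c^\infty(\Gamma;E)$, and we put $\mathcal Nf=\p_\nu v^f|_\Gamma$, using any connection.

\begin{theorem}\label{thm:lin}
Let $P_\beta$, $\beta=1,2$, be operators of Laplace type on bundles $E_\beta$ over compact connected manifolds $M_\beta$ of dimension $n\geq2$, with uniquely solvable Dirichlet problems. Let $\Gamma$ be a common nonempty open subset of the boundaries, over which the bundles are identified. Assume that
\begin{equation}\label{eq:NN}
 \mathcal N_2=\mathcal T\mathcal N_1+\mathcal D,
\end{equation}
where $\mathcal T$ is a bundle endomorphism and $\mathcal D$ is a differential operator of order at most one on $\Gamma$.

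Then there are a conformal diffeomorphism $F:M_1^\circ\cup\Gamma\to M_2^\circ\cup\Gamma$ and a bundle isomorphism $\Phi$ covering it, both equal to the identity over $\Gamma$, such that
\begin{equation}\label{eq:morph}
 v_2^f\circ F=\Phi v_1^f\quad\text{for all }f\in C_c^\infty(\Gamma;E).
\end{equation}
The pullback of $P_2$ by $(F,\Phi)$ is a positive function times $P_1$.
\end{theorem}

\subsection{Sketch of the proof of the main theorem}
We linearize \eqref{eq:mse} at every small solution $u^f$. Theorem \ref{thm:lin} then gives a conformal map $F_f$ between each pair of corresponding graphs. The symmetry of the second linearization shows that the velocity of $F_f(x)$, as $f$ varies, depends only on the $1$-jet of the Jacobi field at $x$. Conformality removes the dependence on the gradient. The maps $F_f$ are therefore restrictions of one ambient map. This map is conformal and preserves minimality, so it is a homothety. Its scale is fixed on $\Gamma$.

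To prove Theorem \ref{thm:lin} we enlarge the set on which the two operators are known to be equivalent. Near a boundary point of this set, the two Green kernels combine into a function $K(x,y)$ that solves one equation in $x$ and the other in $y$. We continue $K$ to $|x-y|\geq r(y)/2$. This expresses a solution of $P_2$ at $y$ as an integral of the corresponding solution of $P_1$ over a sphere of radius $r(y)$. A commutator estimate bounds the density in this integral. The bound makes $P_2-P_1$ so small that $r$ can be decreased, and in the limit $r\to0$ the operators agree.

\subsection{Previous literature}
The smooth anisotropic Calder\'on problem in dimensions $n\geq3$, with data on one boundary patch, is solved in the preprint \cite{O1} of OpenAI. Its sequel \cite{O2} treats connection Laplacians on the trivial Hermitian bundle of rank two. The scheme of our proof of Theorem \ref{thm:lin} is due to these works. This includes the continuation of a mixed Green kernel, the transfer of solutions across shrinking spheres, an angular estimate for the density, and the use of its moments in frames and coordinates built from solutions. We claim no priority for this scheme.

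The theorems of \cite{O1,O2} do not cover general Jacobi operators, which have matrix potentials and act on bundles of any rank. They also exclude $n=2$. In \cite{O2} the matrix valued first moment is controlled through the finite type property of the conformal Killing operator, which needs $n\geq3$. We instead identify the two manifolds so that this moment is exactly trace free, see Lemma \ref{lem:coef}. We prove all the continuation results and estimates that we need, and no statement of \cite{O1,O2} is assumed.

Identifying points through the values of solutions is the Poisson embedding method of \cite{LLS}. It was extended to analytic metrics and potentials in \cite{CLLinT}. Systems on a known surface, with full data, were treated in \cite{AGTU}. Commutator estimates for operators that raise the degree of spherical harmonics go back to \cite{GK}, and degree dependent weights appear in \cite{PS}.

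\subsubsection{Inverse problems for minimal surfaces}
Alexakis, Balehowsky and Nachman \cite{ABN} recovered certain metrics on a $3$-ball from minimal areas. Product metrics were studied in \cite{CLLO}. The planarity assumption of \cite{CLLT23} was removed in \cite{CLT}.

The closest result to ours is \cite{CLLT26}. It recovers a $3$-dimensional region foliated by minimal surfaces, given matching foliations, a known exterior, and full area data for every leaf. From a single surface it recovers the second order normal jet of the metric. The works \cite{ABN,CLLO,CLLT23,CLT,CLLT26} all concern $n=2$, $m=1$ and data on the whole boundary. Theorem \ref{thm:main} removes these three restrictions. It also recovers an open part of $N$ near a single submanifold, which may be unstable.

Results based on integral geometry include \cite{BLST}, for hypersurfaces and conformal perturbations of analytic metrics, and \cite{ALLS}, in dimension three. They use only finite dimensional families of surfaces, and are not contained in our theorem. Variation formulas in higher codimension are developed in \cite{Ch}. Our passage from the maps $F_f$ to an ambient map is related to the classical question of when a contact transformation is a point transformation, see \cite{BGG}.

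\subsection{Relation to the AdS/CFT correspondence}
The proposal of Ryu and Takayanagi \cite{RT} interprets minimal areas as entanglement entropies of boundary regions. In that language, Theorem \ref{thm:main} says that deforming an arbitrarily small part of the edge of one region determines the bulk metric along its entire minimal surface. We treat only compact submanifolds of Riemannian manifolds, and do not consider renormalized areas.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the linearization and a Runge type lemma. Section \ref{sec:calc} develops the continuation results and the commutator estimate. They yield a local uniqueness theorem in Section \ref{sec:local}. Theorems \ref{thm:lin} and \ref{thm:main} are proved in Sections \ref{sec:lin} and \ref{sec:main}. Boundary determination is in the Appendix.

\section{Preliminaries}\label{sec:prelim}
We use standard elliptic theory freely. In particular, a solution of an equation of Laplace type on a connected manifold is zero if it vanishes on an open set, or if it has zero Cauchy data on an open piece of the boundary \cite{Ar}. We refer to this as unique continuation.

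\subsection{Local well posedness and linearization}
Let $\Sigma$ be non-degenerate. The implicit function theorem in $C^{2,\alpha}$ gives the small solutions $u^f$ of \eqref{eq:mse}. By elliptic regularity, $u^f(x)$ is jointly smooth in $x$ and $f$ when $f$ ranges in a finite dimensional affine slice of $U_\delta$.

Let $\gamma^f$ be the metric of the graph of $u^f$, regarded as a metric on $\Sigma$. A section $v$ of $E$ is a vertical vector field along the graph. We split it as $v^\top+v^\perp$. The map $v\mapsto v^\perp$ is an isomorphism onto the normal bundle of the graph, and the linearized equation is the Jacobi equation for $v^\perp$. Hence it has the form $P^fv=0$, where $P^f$ is of Laplace type with metric $\gamma^f$. For small $\delta$ its Dirichlet problem is uniquely solvable.

\begin{lemma}\label{lem:data}
Under either assumption of Theorem \ref{thm:main}, the operators $P^f_1$ and $P^f_2$ satisfy \eqref{eq:NN} for every $f\in U_\delta$.
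\end{lemma}
\begin{proof}
In both cases the data determine a quantity $\Pi(x,u^f,\p u^f)$ on $\Gamma$ whose derivative with respect to the transversal derivative $\p_nu$ is invertible. This is clear for the DN map. For the areas, let $\mathcal L(x,u,\p u)$ be the area integrand in boundary coordinates. By the first variation formula, the derivative of $\mathcal A$ determines $\Pi=\p\mathcal L/\p(\p_nu)$ on $\Gamma$. The Hessian of $\mathcal L$ in $\p_nu$ is the positive definite form $v\mapsto\mathcal L\,(\gamma^f)^{nn}|v^\perp|^2$. Differentiating $\Pi_1=\Pi_2$ in $f$ gives \eqref{eq:NN}.
\end{proof}

\subsection{Prescribing jets of solutions}
Let $P$ and $M$ be as in Theorem \ref{thm:lin}. Take boundary coordinates $(x',t)$, with $t\geq0$ on $M$, and a smooth $\chi\geq0$ such that $\Gamma_0=\{\chi>0\}\Subset\Gamma$ is a small ball. \emph{Attaching a cap} along $\Gamma_0$ means adding $\{-\eps\chi(x')\leq t\leq0\}$ to $M$ and extending $P$ smoothly. For small $\eps$ the Dirichlet problem remains uniquely solvable, since it pulls back to a small perturbation of the original one.

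\begin{lemma}\label{lem:runge}
Fix finitely many distinct points of $M$. At each interior one, prescribe a $2$-jet of $u$ that satisfies $Pu=0$ at that point. At each boundary one, prescribe a $1$-jet of $\p_\nu u|_{\p M}$.

a) If $\omega\Subset M^\circ$ is open and nonempty, these jets are attained by some $u$ with $Pu\in C_c^\infty(\omega)$ and $u|_{\p M}=0$.

b) They are also attained by some $v^f$, with $f\in C_c^\infty(\Gamma;E)$ vanishing near the given points. Moreover, every $1$-jet at a point of $\Gamma$ is attained by some $v^f$.
\end{lemma}
\begin{proof}
Let $\ell=\ell_{\rm int}+\ell_\p$ be a linear functional of the interior $2$-jets and the boundary jets which annihilates all $u$ in a). The distribution $w:s\mapsto\ell(P^{-1}s)$ on $M^\circ$ solves $P^tw=\ell_{\rm int}$ and vanishes on $\omega$. The complement of a finite set is connected, so $w$ is supported at the given interior points.

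The operator $P^t$ raises the order of a point supported distribution by exactly two. Thus $w$ has order zero, and $\ell_{\rm int}(u)=\sum_pc_p\cdot Pu(p)$. Consequently $\ell_\p(P^{-1}s)=0$ for all $s\in C^\infty_c(M^\circ)$. By Green's formula, the solution of $P^t$ with the distribution $\ell_\p$ as Dirichlet data is then zero. Hence $\ell_\p=0$, and a) follows by duality.

For b), attach a cap away from the points, take $\omega$ inside it, and restrict the solutions to $M$. For the last claim, first choose $f$ with the required tangential jet, and then correct the normal derivative by b).
\end{proof}

\section{Solutions in two variables and their calculus}\label{sec:calc}

\subsection{Continuation in two variables}
Let $Q_1,Q_2$ be operators of Laplace type on $\R^m$-valued functions in open subsets of $\R^n$. A \emph{bisolution} is a function $K(x,y)$ with values in $\R^m\otimes\R^m$ such that $Q_1K=Q_2K=0$. Here $Q_1$ acts on $x$ and the first factor, and $Q_2$ on $y$ and the second. Since $Q_1+Q_2$ is of Laplace type, bisolutions have unique continuation.

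We need uniformity in a parameter. In this subsection $Q_1,Q_2$ may depend smoothly on $\rho\in[0,\rho_0]$. A bisolution near a compact set then means a uniformly bounded family $K_\rho$, defined on a fixed neighborhood for all small $\rho>0$. Two families are identified if they agree near the set for all small $\rho$. On other sets these conditions are imposed locally. Geometric conditions refer to $\rho=0$. A single bisolution is the case of a constant family.

\begin{definition}
A function $\phi(x,y)$ is \emph{admissible} at a point if it is smooth nearby, $d\phi\neq0$ there, and the following holds. There are metrics $\hat g_i$ conformal to those of $Q_i$, and quadratic forms $A_i$ with positive $\hat g_i$-trace on every $2$-plane, such that the Hessian of $\phi$ for $\hat g_1\oplus\hat g_2$ is at least $A_1\oplus A_2$ at the point.
\end{definition}

\begin{lemma}\label{lem:hartogs}
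Let $\phi$ be admissible at $z$. A bisolution given near $z$ on $\{\phi>\phi(z)\}$ extends to a neighborhood of $z$.
\end{lemma}
\begin{proof}
Take $z=0$ and $\phi(0)=0$. Choose quadratic polynomials $\varphi_1(x),\varphi_2(y)$ vanishing at $0$, with $d\varphi_1+d\varphi_2=d\phi$ and with nondegenerate $\hat g_i$-Hessians $A_i-\eps\hat g_i$ at $0$. Here $\eps>0$ is small. On a small ball $B=B_R$ these Hessians have positive trace on all $2$-planes, and for some $c>0$
\[
 \phi\geq\phi_0:=\varphi_1(x)+\varphi_2(y)+c|x|^2+c|y|^2\quad\text{on }\ol B\times\ol B .
\]
We may also assume that $\varphi_1(t\e)>0$ for $0<t\leq R$ and some unit vector $\e$.

\emph{Carleman estimates.} For every $\delta>0$ there are continuous $\psi_i$ with $|\psi_i-\varphi_i|\leq\delta$ such that, for large $\lambda$ and uniformly for small $\rho$,
\begin{equation}\label{eq:carl}
 \norm{e^{\lambda\psi_i}w}_{L^2}\leq C\norm{e^{\lambda\psi_i}Q_iw}_{L^2},\qquad w\in H_0^2(B).
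\end{equation}
Indeed, away from critical points the trace condition implies H\"ormander's bracket condition. Hence \cite[Chapter VIII]{Ho}
\[
 \lambda^{3/2}\norm{e^{\lambda\varphi_i}w}+\lambda^{1/2}\norm{e^{\lambda\varphi_i}\nabla w}\leq C\norm{e^{\lambda\varphi_i}Q_iw},
\]
the matrix lower order terms being absorbed. If $d\varphi_i(0)\neq0$ we take $\psi_i=\varphi_i$.

If $d\varphi_i(0)=0$ we use two weights, as in \cite{Bu}. Let $\xi$ be an eigenvector of the Hessian with eigenvalue $a>0$, and put $\varphi^\pm=\varphi_i\pm t\,\xi\cdot x$ with $t>0$ small. The only critical point of $\varphi^\pm$ is $\mp t\xi/a$, and $\varphi^\pm<\varphi^\mp$ near it. Apply the last estimate for each $\varphi^\pm$, after cutting $w$ off near its critical point, and add. Each cutoff error is absorbed by the other estimate. This gives \eqref{eq:carl} with $\psi_i=\max(\varphi^+,\varphi^-)$.

\emph{Cutoffs.} Choose $\eta>0$ with $10\eta<\min(cR^2/4,\varphi_1(R\e/4))$. Choose $R'<R$ with $|\varphi_2|+c|y|^2\leq\eta$ on $B_{R'}$, and put $\delta=cR'^2/40\leq\eta$. Write $\theta=\varphi_1+c|x|^2$. Let $\chi(x)$ vanish near $\{\theta\leq\eta\}$ and equal $1$ on $\{\theta\geq2\eta\}$. Let $\chi_0\in C_c^\infty(B)$ equal $1$ on $B_{R/2}$. For $y\in B_{R'}$ define
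\[
 S=\chi_0Q_1(\chi K).
\]
Then $Q_2S=0$, and $S$ is supported in $\{\theta\leq2\eta\}$.

Let $Q_1^tv=0$ in $B$ with $\norm{e^{-\lambda\psi_1}v}\leq1$, and put $w(y)=\int v\cdot S(\cdot,y)\,dx$. For fixed $y$, let $\chi_y$ be a function of $\phi_0(\cdot,y)$ equal to $0$ for $\phi_0\leq\delta$ and to $1$ for $\phi_0\geq2\delta$. Since $Q_1^tv=0$,
\[
 w(y)=\int v\cdot\chi_0Q_1(\chi_yK)\,dx-\int v\cdot[Q_1,\chi_0]\big((\chi-\chi_y)K\big)\,dx .
\]
The same formula holds with $\p_yw$ and $\p_yK$ in place of $w$ and $K$. The first integrand is supported where $\varphi_1\leq2\delta-\varphi_2(y)-c|y|^2$. The second is supported where $\theta\leq3\eta$ and $|x|\geq R/2$, so that $\varphi_1\leq-7\eta$. Therefore
\[
 |w|+|\nabla w|\leq Ce^{\lambda(3\delta-\varphi_2(y)-c|y|^2)}.
\]
Now $Q_2w=0$. Apply \eqref{eq:carl} to $w$ times a cutoff in $B_{R'}$ that equals $1$ on $B_{R'/2}$. We get $\norm{e^{\lambda\psi_2}w}_{L^2(B_{R'/2})}\leq Ce^{-6\delta\lambda}$. By interior estimates,
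\begin{equation}\label{eq:wsmall}
 |w(y)|\leq Ce^{-4\delta\lambda}
\end{equation}
for $y$ in a fixed smaller ball about $0$.

\emph{The extension.} For such $y$, write $S=Q_1U_\lambda+S_\lambda$, where $U_\lambda\in H_0^2(B)$ and $S_\lambda$ is orthogonal to $Q_1H_0^2(B)$ in $L^2(e^{2\lambda\psi_1}dx)$. This range is closed by \eqref{eq:carl}. The decomposition is made for each value of the second index. It is linear in $S$, so $Q_2U_\lambda=0$.

The function $e^{2\lambda\psi_1}S_\lambda$ is annihilated by $Q_1^t$. Thus \eqref{eq:wsmall} gives $\norm{e^{\lambda\psi_1}S_\lambda}\leq Ce^{-4\delta\lambda}$, and \eqref{eq:carl} gives
\[
 \norm{e^{\lambda\psi_1}(U_{\lambda+1}-U_\lambda)}\leq Ce^{-4\delta\lambda},\qquad
 \norm{e^{\lambda\psi_1}U_\lambda}\leq Ce^{3\eta\lambda}.
\]
As $\lambda\to\infty$ through the integers, $U_\lambda$ converges in $L^2(\{\varphi_1>-\delta\})$ to a function $U$ with $Q_1U=S$ and $Q_2U=0$. The second bound shows that $U=0$ near $x=R\e/4$.

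Hence $\chi K-U$ is a bisolution near the segment $[0,R\e/4]\times\{0\}$, and it equals $K$ near the far endpoint. Apart from $0$, the segment lies in $\{\phi>0\}$. This set is locally connected at $0$ because $d\phi\neq0$. By unique continuation, $\chi K-U$ extends $K$. Only the values of $K$ on a fixed compact subset of $\{\phi>0\}$ were used, and all bounds are uniform in $\rho$.
\end{proof}

\begin{lemma}\label{lem:slide}
Let $O=O_1\times O_2$ be a product of bounded open sets and let $c<c'$. Let $\phi$ be continuous near $\ol O$ and admissible on $\ol O\cap\{c\leq\phi\leq c'\}$. Put
\[
 \mathcal Z_t=(\ol O\cap\{\phi\geq t\})\cup(\p O\cap\{\phi\geq c\}).
\]
Then every bisolution near $\mathcal Z_{c'}$ extends to a bisolution near $\mathcal Z_c$.
\end{lemma}
\begin{proof}
An extension to $\mathcal Z_t$ is unique. Indeed, the set where the germs of two extensions differ is open and closed in $\mathcal Z_t$ and lies in $O\cap\{\phi<c'\}$. Since $d\phi\neq0$ there, $\phi$ cannot attain a maximum on it, so it is empty.

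By compactness, an extension to $\mathcal Z_t$ with $t>c$ is also one for slightly smaller $t$. It remains to extend $K$ to $\mathcal Z_t$, given extensions to $\mathcal Z_{t'}$ for all $t'>t$. At points of $O\cap\{\phi=t\}$ we use Lemma \ref{lem:hartogs}.

At $z\in\p O\cap\{\phi=t\}$ we use the given germ $K_z$. Let $V$ be a small neighborhood of $z$ with $V^+=V\cap\{\phi>t\}$ connected. The function equal to $K$ on $V^+\cap\ol O$ and to $K_z$ on $V^+\setminus O$ is a bisolution. Moreover $V^+\setminus O$ is nonempty. For if, say, $z=(x,y)$ with $x\in\p O_1$, then admissibility prevents $\phi(x,\cdot)$ from having a local maximum at $y$. Hence $K=K_z$ on $V^+\cap\ol O$. The local extensions are compatible by unique continuation.
\end{proof}

\subsection{Choices of radii}
For the rest of this section, $P_{1,\rho}$ and $P_{2,\rho}$ are operators of Laplace type on $\{1/8\leq|y|\leq4\}$. They depend smoothly on $\rho\in[0,\rho_0]$ and equal $\Delta=\sum\p_j^2$ at $\rho=0$. We denote their metrics by $g_{\beta,\rho}$, and put
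\[
 h_\rho=g_{2,\rho}^{-1}-g_{1,\rho}^{-1},\qquad \Omega=\{1/2<|y|<2\}.
\]
Bisolutions refer to $Q_1=P_{1,\rho}^t$ and $Q_2=P_{2,\rho}$.

For $t\geq1$ and a large constant $L_0$ define
\begin{equation}\label{eq:r}
 r=e^{-L},\qquad L(y)=L_0+\sum_{j\geq1}\min\{1,(t-j+1)_+\}\,s^j,\qquad s=\tfrac32|y|^2 .
\end{equation}
Let $\tau=(1+|\nabla L|^2)^{1/2}$. With constants independent of $t$ and $L_0\geq1$, we have
\begin{equation}\label{eq:L}
 \nabla^2L\geq c\tau I,\qquad|\nabla^2L|\leq C\tau^2,\qquad|\p^\gamma L|\leq C_\gamma L^{|\gamma|+1}.
\end{equation}
The first bound follows from $\nabla^2L=3L_sI+9L_{ss}\,y\otimes y$ and $L_s\geq1$. The others follow by comparing the coefficients of $L_{ss}$ with those of $L_s^2$, and those of $\p_s^kL$ with those of $L^{k+1}$.

As $t\to\infty$, $r$ decreases to zero on $|y|\geq5/6$. On $|y|\leq3/4$, the function $L$ stays bounded together with all its derivatives. For any fixed $k$, the quantity $rL^k$ is uniformly small if $L_0$ is large.

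Below we take $L_0$ large and then $\rho$ small, both independently of $t$. We consider radii for which
\begin{equation}\label{eq:hsmall}
 |\p^\gamma h_\rho|\leq r^2\quad\text{on }\ol\Omega,\qquad|\gamma|\leq5 .
\end{equation}

\begin{lemma}\label{lem:tube}
Fix $\rho$ and assume \eqref{eq:hsmall}. The distance function $\phi(x,y)$ of $\hat g_1=r^{-2}g_{1,\rho}$ is admissible wherever $y\in\ol\Omega$ and $1/4\leq\phi\leq2$.
\end{lemma}
\begin{proof}
After dilating $B(y,100r(y))$ by $1/r(y)$, the metric $\hat g_1$ is $C^3$-close to the Euclidean one. So $\phi$ is smooth at the points in question, $d\phi\neq0$, and $\phi$ is close to $|x-y|/r(y)$. In terms of $g_{1,\rho}$, the sectional curvature of $\hat g_1$ on a plane $\Pi$ is
\[
 \widehat{\sec}(\Pi)=r^2\big(\sec(\Pi)-\tr_\Pi\operatorname{Hess}L+|dL|_\Pi^2-|dL|^2\big)\leq-cr^2 .
\]
Let $J$ be the normal Jacobi field along the geodesic from $x$ to $y$ with end values $\xi^\perp,\eta^\perp$. By the second variation formula, the Hessian of $\phi$ for $\hat g_1\oplus\hat g_1$ in the direction $(\xi,\eta)$ is
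\[
 \int\big(|J'|^2-\widehat{\sec}\,|J|^2\big)\geq c\,r(y)^2\big(|\xi^\perp|^2+|\eta^\perp|^2\big),
\]
with norms taken in $\hat g_1$.

Now use $\hat g_2=r^{-2}g_{2,\rho}$ in the second factor. The Christoffel symbols change by $O(\tau r^2)$ in the original coordinates. The Hessian therefore changes by $O(\tau r^3)|\eta|^2$. Since $\tau r$ is small, the traces on $2$-planes remain positive.
\end{proof}

\subsection{Calculus on small spheres}
Let $\Sp\subset\R^n$ be the unit sphere, with variable $w$. Let $\mathcal H_k\subset L^2(\Sp)$ be the space of harmonic polynomials homogeneous of degree $k$. We define $\mu$ to be $k+1$ on $\mathcal H_k$. Then $\mu-1$ is the DN map of the unit ball, and powers of $\mu$ define the Sobolev norms on $\Sp$.

Let $Z_a^*:\mathcal H_{k+1}\to\mathcal H_k$ be $\p/\p w_a$, and let $Z_a$ be its adjoint. Note that $\sum Z_a^2=0$. Put
\[
 C_{ab}=[Z_b^*,Z_a],\qquad \mathcal C(V)=\langle C_{ab}V_b,V_a\rangle\quad\text{for }V\in\mathcal H_k^n .
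\]

\begin{lemma}\label{lem:alg}
On $\mathcal H_k$ we have $0\leq\mathcal C(V)\leq C\mu\norm V^2$ and $\mu^2\leq Z_a^*Z_a\leq C\mu^2$. Moreover $\eta_a\eta_bC_{ab}\geq\mu|\eta|^2$ for $\eta\in\R^n$.
\end{lemma}
\begin{proof}
For $k=0$ we have $Z_a1=nw_a$ and $C_{ab}=n\delta_{ab}$. Let $k\geq1$ and $\vartheta=2k+n-2\geq2k$. By the divergence theorem, $Z_ap$ is $\vartheta+2$ times the harmonic part of $w_ap$:
\[
 Z_ap=(\vartheta+2)\big(w_ap-\vartheta^{-1}|w|^2\p_ap\big).
\]
Euler's identity gives $Z_aZ_a^*=k\vartheta$. Differentiating the formula for $Z_ap$ and taking harmonic parts gives
\[
 C_{ab}=(\vartheta+2)\delta_{ab}+\frac2\vartheta Z_aZ_b^*-\frac{2(\vartheta+2)}{\vartheta^2}Z_bZ_a^* .
\]
The middle term contributes $\frac2\vartheta\norm{Z_a^*V_a}^2\geq0$ to $\mathcal C(V)$. By Cauchy--Schwarz, $|\langle Z_a^*V_b,Z_b^*V_a\rangle|\leq k\vartheta\norm V^2$. Hence
\[
 \mathcal C(V)\geq(\vartheta+2)(1-2k/\vartheta)\norm V^2\geq0 .
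\]
Next, $C_{11}=\vartheta+2-4\vartheta^{-2}Z_1Z_1^*\geq\vartheta\geq\mu$, and rotation invariance gives the claim for general $\eta$. Finally $Z_a^*Z_a=C_{aa}+k\vartheta\geq(n+k)\vartheta\geq\mu^2$. The upper bounds follow from the same formulas.
\end{proof}

We write $\Psi^k$ for the classical matrix pseudodifferential operators of order $k$ on $\Sp$ whose symbol of order $k$ is scalar. Thus $[\Psi^k,\Psi^l]$ consists of operators of order $k+l-1$.

Let $A(y)$ be the positive square root of $g_{1,\rho}^{-1}(y)$. Put $Y_a=A_a^j\p_j$ and $L_a=Y_aL$. For a solution $u$ of $P_{1,\rho}u=0$ near the ellipsoid $\mathcal B_y=\{y+r(y)A(y)w:|w|\leq1\}$, put
\[
 U(y,w)=u(y+r(y)A(y)w),\qquad w\in\Sp .
\]
For fixed $y$ these traces are dense in $L^2(\Sp)$, as one sees by solving Dirichlet problems on slightly larger ellipsoids.

In the variable $w$, the equation on the unit ball depends smoothly on $(y,r,\rho)$, and it is Laplace's equation when $r=0$ or $\rho=0$. Its DN map is therefore a smooth family in $\Psi^1$. The map taking $U$ to the trace of the derivative in $w_a$ thus has the form $G_a=Z_a^*+\rho rG_a'(y,r,\rho)$, with $G_a'$ smooth in $\Psi^1$. By the chain rule,
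\[
 Y_aU=\big(r^{-1}G_a-L_aw_bG_b+(A^{-1}Y_aA)_{cb}w_bG_c\big)U .
\]
Here $w_bZ_b^*=\mu-1$ and $Y_aA=O(\rho)$.

For a smooth $m\times m$ matrix $f(y,w)$, write $(f,U)=\int_\Sp fU\,dw$. Taking adjoints, which act on the rows of $f$, we obtain $Y_a(f,U)=(D_af,U)$ with
\begin{equation}\label{eq:D}
 D_a=r^{-1}Z_a+Y_a-L_a(\mu-1)+\rho\,\mathcal E_a .
\end{equation}
By \eqref{eq:L}, $\mathcal E_a$ and its $y$-derivatives are bounded in $\Psi^1$, uniformly in $t$, $L_0$ and $\rho$.

Write $P_{2,\rho}=(\delta^{ab}+h^{ab})Y_aY_b+b^aY_a+b^0$. Here $h^{ab}$ are the frame components of $h_\rho$, and $b^a,b^0$ are $O(\rho)$. Then
\begin{equation}\label{eq:calP}
 P_{2,\rho}(f,U)=(\mathcal Pf,U),\qquad\mathcal P=(\delta^{ab}+h^{ab})D_aD_b+b^aD_a+b^0 .
\end{equation}

\begin{proposition}\label{prop:est}
Assume \eqref{eq:hsmall}. There is $C$, independent of $t$ and $\rho$, such that
\[
 \norm{r^{-1}f}_{L^2(\Omega\times\Sp)}\leq C\norm{\mathcal Pf}_{L^2(\Omega\times\Sp)},\qquad f\in C_c^\infty(\Omega\times\Sp).
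\]
\end{proposition}
\begin{proof}
Put $\mathcal Q=\mathcal Pr^2$, $\psi=r^{-2}f$ and $F=r\psi$. Define
\[
 \norm F_*^2=\norm{\tau^{1/2}\mu^{3/2}F}^2+\norm{\tau^{-1/2}\mu^{1/2}\p_yF}^2 .
\]
Since $\norm{\mathcal Q\psi}^2\geq\langle[\mathcal Q^*,\mathcal Q]\psi,\psi\rangle$, it suffices to bound this commutator below by $c\norm F_*^2$.

\emph{Decomposition of $\mathcal Q$.} Let $\tilde Y_a=Y_a+\frac12\operatorname{div}Y_a$, which is skew-adjoint. Put
\[
 d_a=\tilde Y_a-L_a\mu,\qquad X=Z_ad_ar .
\]
The relations $\mu Z_a=Z_a(\mu+1)$ and $Y_ar=-L_ar$ have two consequences. First, $r^{-1}Z_b$ commutes with $Y_a-L_a(\mu-1)$. Second,
\begin{equation}\label{eq:Xstar}
 X^*=Z_a^*d_a^*r .
\end{equation}
Using the first fact, $\sum Z_a^2=0$ and \eqref{eq:hsmall}, we expand \eqref{eq:calP} as
\[
 \mathcal Q=2X+\rho rS+\mathcal R,\qquad
 \mathcal R=\p_j\,r^2g_{2,\rho}^{jk}\,\p_k+S^j\p_j+S^0 .
\]
Here $S$ is bounded in $\Psi^2$, while $S^j\in\Psi^1$ and $S^0\in\Psi^2$ are $O(r^2L^C)$. These bounds hold with up to three derivatives in $y$. Also $X=rZ_aY_a+S'$, where $S'$ is $O(r\tau)$ in $\Psi^2$.

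\emph{The main term.} The operator $[X^*,X]$ preserves degrees, so we may take $F$ with values in $\mathcal H_k$. By \eqref{eq:Xstar} and integration by parts,
\begin{equation}\label{eq:comm}
 \norm{X\psi}^2-\norm{X^*\psi}^2=\langle Z_a[d_b^*,d_a]F,Z_bF\rangle+\int\mathcal C(d^*F)\,dy,
\end{equation}
where $d^*F=(d_a^*F)_{a=1}^n$. We have
\[
 [d_b^*,d_a]=\mu(Y_aY_bL+Y_bY_aL)+[\tilde Y_a,\tilde Y_b].
\]
The matrix in parentheses is at least $c\tau I$ by \eqref{eq:L}. The last commutator is a first order operator with coefficients $O(\rho)$. By Lemma \ref{lem:alg}, the first term in \eqref{eq:comm} is therefore at least
\[
 c\mu^3\norm{\tau^{1/2}F}^2-C\rho\norm F_*^2 .
\]

The second term is nonnegative. It also controls the gradient. With $G=\tau^{-1/2}F$, \eqref{eq:L} gives
\[
 \tau^{-1/2}d_a^*F=-\p_aG+O\big(\rho|\p_yG|+\mu\tau|G|\big).
\]
Plancherel's theorem and Lemma \ref{lem:alg} give $\int\mathcal C(\p_yG)\,dy\geq\mu\norm{\p_yG}^2$. Since $\tau\geq1$ and $\mathcal C(V+V')\geq\frac12\mathcal C(V)-\mathcal C(V')$, we get
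\[
 \int\mathcal C(d^*F)\,dy\geq c\mu\norm{\tau^{-1/2}\p_yF}^2-C\mu^3\norm{\tau^{1/2}F}^2 .
\]
Use this for a small fixed fraction of the second term in \eqref{eq:comm}, and discard the rest. Summing over $k$, we obtain for small $\rho$
\[
 \langle[X^*,X]\psi,\psi\rangle\geq c\norm F_*^2 .
\]

\emph{The error terms.} Consider first $[X^*,\rho rS]$, its adjoint, and $[\rho rS^*,\rho rS]$. As the principal symbols are scalar, these have the form $\rho r^2(T_2^j\p_j+\tau T_3)$, where $T_2^j$ and $T_3$ are bounded families of orders $2$ and $3$. Since $r\p_j\psi=\p_jF+(\p_jL)F$, they contribute at most $C\rho\norm F_*^2$.

The remaining commutators contain $\mathcal R$ or $\mathcal R^*$. The first summand of $\mathcal R$ is scalar and symmetric, so its commutator with its adjoint vanishes. All the other commutators have the form
\[
 \sum_{|\gamma|\leq2}T_\gamma\p_y^\gamma,\qquad T_\gamma\text{ of order }3-|\gamma|\text{ and size }O(r^3L^C).
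\]
For $|\gamma|=2$ the same bound holds for $\p_yT_\gamma$, and we integrate by parts once in $y$. These terms contribute at most $C\sup(rL^{C'})\norm F_*^2$. For large $L_0$ and small $\rho$, all errors are absorbed by the main term.
\end{proof}

\section{Asymptotic analysis of the transfer of solutions}\label{sec:local}
In this section $P_1,P_2$ are operators of Laplace type on $\R^m$-valued functions in a neighborhood of $0\in\R^n$. We assume that they annihilate constants, that $g_1(0)=I$, and that
\[
 h:=g_2^{-1}-g_1^{-1}\quad\text{is trace free with respect to }g_1 .
\]
Thus $P_2-P_1=h^{jk}\p_j\p_k+b^j\p_j$. Let $B$ be a small open ball with $0\in\p B$. We make three further assumptions.

\begin{enumerate}
\item[(A)] $P_1=P_2$ in $B$.
\item[(B)] There are matrix functions $V,\tilde V$ with $m$ rows such that $P_1V=0$, $P_2\tilde V=0$, and $V=\tilde V$ in $B$. At each $x$, the $2$-jets of the columns of $V$ span all $2$-jets with $P_1u(x)=0$. There are smooth matrices $c^j(x)$, $j=1,\dots,n$, with
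\begin{equation}\label{eq:cj}
 Vc^j=0,\qquad(\p_lV)c^j=\delta_l^jI,\qquad\tr(\tilde Vc^j)=0 .
\end{equation}
\item[(C)] There is a bisolution $K$ of $(P_1^t,P_2)$ on the set where $x\neq y$ and at least one of $x,y$ lies in $B$. It satisfies $|K|\leq C|x-y|^{1-n}$, and $\int K(x,y)P_1w(x)\,dx=w(y)$ for $y\in B$ and all test functions $w$.
\end{enumerate}

\begin{proposition}\label{prop:local}
Under these assumptions, $P_1=P_2$ in a neighborhood of $0$.
\end{proposition}

\subsection{Moments and coefficients}
Define
\[
 \Theta=\tilde V-V,\qquad\alpha^j=\Theta c^j,\qquad\Theta'=\Theta-\alpha^j\p_jV .
\]
By \eqref{eq:cj}, the $m\times m$ matrices $\alpha^j$ are trace free.

\begin{lemma}\label{lem:coef}
The entries of $h$ and $b^j$ are linear combinations, with smooth coefficients, of entries of $\p^\gamma\Theta$, $|\gamma|\leq2$. The entries of $h$ are also such combinations of entries of $\p^\gamma\Theta'$ and of products of entries of $\p^\gamma\Theta$ and $\p^{\gamma'}\Theta$, where $|\gamma|,|\gamma'|\leq2$.
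\end{lemma}
\begin{proof}
We have $(P_2-P_1)V=-P_2\Theta$. By (B), the pointwise map $(h,b)\mapsto h^{jk}\p_j\p_kV+b^j\p_jV$ is injective when $h$ is restricted to be trace free. This proves the first claim. For the second, write the identity as
\begin{equation}\label{eq:mom}
 (P_2-P_1)V+P_1(\alpha^j\p_jV)=-P_2\Theta'-(P_2-P_1)(\alpha^j\p_jV).
\end{equation}
Let $P_1=g_1^{jk}\p_j\p_k+B^k\p_k$. Since $P_1V=0$, the expression $P_1(\alpha^j\p_jV)$ is a combination of first and second derivatives of $V$. The coefficient of $\p_j\p_kV$ is
\[
 2g_1^{kl}\p_l\alpha^j+[B^k,\alpha^j]-\alpha^l\p_lg_1^{jk},
\]
which is a trace free $m\times m$ matrix.

Let $H_{jk}(x)$ be smooth and symmetric, with $g_1^{jk}H_{jk}=0$. By (B) there is a smooth matrix $c$ with $(\p_jV)c=0$ and $(\p_j\p_kV)c=H_{jk}I$. Multiply \eqref{eq:mom} on the right by $c$ and take the trace. The left side becomes $m\,h^{jk}H_{jk}$. The right side has the required form by the first claim.
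\end{proof}

\subsection{Rescaling and the first continuation}
Let $\e$ be the inner unit normal of $B$ at $0$, and put $\kappa_\rho(y)=\rho(\e+y/|y|^2)$. For small $\rho$ this maps $\{|y|>1\}$ into $B$, and $\kappa_\rho(-\e)=0$. We transform functions by $u\mapsto|y|^{2-n}u\circ\kappa_\rho$, and define
\begin{align*}
 P_{\beta,\rho}\big(|y|^{2-n}u\circ\kappa_\rho\big)&=\rho^2|y|^{-n-2}(P_\beta u)\circ\kappa_\rho,\\
 K_\rho(x,y)&=\rho^{n-2}(|x||y|)^{2-n}K(\kappa_\rho(x),\kappa_\rho(y)).
\end{align*}
On compact subsets of $\R^n\setminus\{0\}$, the operators $P_{\beta,\rho}$ are smooth in $\rho\geq0$. They equal $\Delta$ at $\rho=0$ by Kelvin's formula. The kernel $K_\rho$ is a bisolution and has the reproducing property in (C), with $\{|y|>1\}$ in place of $B$. The family $\rho K_\rho$ is locally bounded off the diagonal.

The functions $h,b^j,\Theta,\Theta'$ vanish in $B$, and hence to infinite order at $0$. Their compositions with $\kappa_\rho$ are therefore $O(\rho^\infty)$ with all derivatives. We refer to this as flatness.

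Fix $L_0$ as in Section \ref{sec:calc}. Choose $1=t_0<t_1<\cdots\to\infty$ so that the corresponding radii \eqref{eq:r} satisfy $r_i/2\leq r_{i+1}\leq r_i$. Choose $\eps_0>0$ with $r_0\geq10\eps_0$ on $\ol\Omega$, and with $r_i\geq10\eps_0$ on $|y|\leq3/4$ for all $i$. Let $\Omega'=\{1/4<|x|<3\}$.

\begin{lemma}\label{lem:first}
For small $\rho$ there is a bisolution $K^\sharp$ on a fixed neighborhood of $\{(x,y)\in\ol{\Omega'}\times\ol{\Omega'}:|x-y|\geq\eps_0\}$, which is $O(\rho^{-1})$ and equals $K_\rho$ where $|y|>1$.
\end{lemma}
\begin{proof}
Let $\ell(s)=s^2+\log s$ and $c=2\ell(3)+1$, and put
\[
 \phi(x,y)=a|x-y|^2+\ell(|x|)+\ell(|y|).
\]
Take $a$ so large that $\phi\geq c$ on the set in the statement. The Hessian of $\log|x|$ has nonnegative trace on every $2$-plane, and the radial derivative of $\phi$ is positive. Thus $\phi$ is admissible for the Euclidean metrics.

Let $O_1=O_2=\{\sigma<|x|<3\}$, with $\sigma<1/4$ so small that $\phi<c$ when $|x|=\sigma$ or $|y|=\sigma$. We also have $\phi<c$ on the diagonal. Hence the family $\rho K_\rho$ is a bisolution near $\p O\cap\{\phi\geq c\}$. Apply Lemma \ref{lem:slide} with $c'>\max_{\ol O}\phi$. Agreement with $K_\rho$ propagates from $|y|=3$, since the part of our set with $|y|>1$ is connected.
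\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
We show that, for one sufficiently small $\rho$, the following statements hold for all $i$.
\begin{enumerate}
\item[(a$_i$)] Condition \eqref{eq:hsmall} holds with $r=r_i$, and the lower order coefficients of $P_{2,\rho}-P_{1,\rho}$ are bounded by $r_i$ on $\ol\Omega$.
\item[(b$_i$)] There is a bisolution $K^i$ near $\{(x,y)\in\ol{\Omega'}\times\ol\Omega:|x-y|\geq r_i(y)/2\}$, equal to $K_\rho$ where $|y|>1$ and to $K^\sharp$ where $|y|\leq3/4$.
\end{enumerate}
For $i=0$ they follow from flatness and Lemma \ref{lem:first}. Assume them for some $i$, and write $r=r_i$. All constants below are independent of $i$ and $\rho$.

\emph{The transfer operator.} If $P_{1,\rho}u=0$ near $\mathcal B_y$, put
\[
 Tu(y)=\int K^i(x,y)P_{1,\rho}(\chi u)(x)\,dx .
\]
Here $\chi$ is supported in the interior of $\mathcal B_y$ and equals $1$ near $\ol B(y,r(y)/2)$. The value does not depend on $\chi$, because $K^i$ solves the transposed equation in $x$. Keeping $\chi$ locally fixed, we see that $P_{2,\rho}Tu=0$.

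By (C), $Tu=u$ for $|y|>1$. By unique continuation in $\Omega$, the operator $T$ takes the transform of $V$ to that of $\tilde V$. For the same reason it fixes the transforms of constants.

Representing $u$ inside $\mathcal B_y$ by the Poisson kernel, we write $Tu-u=(f,U)$. The density $f$ is smooth and vanishes for $|y|>1$. By \eqref{eq:calP},
\[
 (\mathcal Pf,U)=-(P_{2,\rho}-P_{1,\rho})u(y).
\]
Interior estimates give $|\p^\gamma u(y)|\leq Cr^{-|\gamma|}\norm{U(y)}_{L^2(\Sp)}$. By (a$_i$) and the density of the traces, $\norm{\mathcal Pf(y)}_{L^2(\Sp)}\leq C$.

For $|y|\leq2/3$ we have $K^i=K^\sharp$, and the radii are bounded below with bounded derivatives. So $f$ and its derivatives are $O(\rho^{-1})$ there. Apply Proposition \ref{prop:est} to $f$ times a cutoff that vanishes near $|y|=1/2$ and equals $1$ for $|y|\geq2/3$. This gives
\begin{equation}\label{eq:fbound}
 \norm{r^{-1}f}_{L^2(\{2/3<|y|<2\}\times\Sp)}\leq C\rho^{-1}.
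\end{equation}

\emph{Proof of \textup{(a$_{i+1}$)}.} Let $z=\kappa_\rho(y)$. The solutions
\[
 V-V(z)\qquad\text{and}\qquad V-V(z)-Vc^j(z)\p_jV(z)
\]
are $O(r)$ and $O(r^2)$ respectively on $\kappa_\rho(\mathcal B_y)$. Applying $T-I$ to their transforms and evaluating at $y$ gives $|y|^{2-n}\Theta(z)$ and $|y|^{2-n}\Theta'(z)$. Write $\Theta_\rho=\Theta\circ\kappa_\rho$ and $\Theta'_\rho=\Theta'\circ\kappa_\rho$. Then \eqref{eq:fbound} yields
\[
 \norm{r^{-2}\Theta_\rho}_{L^2(2/3<|y|<2)}+\norm{r^{-3}\Theta'_\rho}_{L^2(2/3<|y|<2)}\leq C\rho^{-1}.
\]

Let $3/4\leq|y|\leq1$ and $\ell=c\,r(y)^\eps$, where $\eps(7+n/2)=1/8$ and $c$ is small. By \eqref{eq:L}, $r$ is comparable to $r(y)$ on $B(y,\ell)$. Taylor's formula and the equivalence of norms on polynomials give, for $|\gamma|\leq7$ and any $k>7$,
\[
 |\p^\gamma\Theta_\rho(y)|\leq C_k\big(\ell^{-7-n/2}\norm{\Theta_\rho}_{L^2(B(y,\ell))}+\ell^{k-7}\norm{\Theta_\rho}_{C^k}\big).
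\]
For large $k$ the right side is at most $C\rho^{-1}r^{15/8}$. In the same way $|\p^\gamma\Theta'_\rho|\leq C\rho^{-1}r^{23/8}$. Taking weighted geometric means with the flatness bounds, we obtain
\[
 |\p^\gamma\Theta_\rho|\leq C\rho^3r^{7/4},\qquad|\p^\gamma\Theta'_\rho|\leq C\rho^3r^{11/4},\qquad|\gamma|\leq7 .
\]
These bounds hold on all of $\ol\Omega$. For $|y|\leq3/4$ they follow from flatness, and for $|y|\geq1$ the functions vanish.

Now use Lemma \ref{lem:coef}, noting that two derivatives in the original coordinates cost a factor $\rho^{-2}$. We find $|\p^\gamma h_\rho|\leq C\rho r^{11/4}$ for $|\gamma|\leq5$. The lower order coefficients of $P_{2,\rho}-P_{1,\rho}$ are at most $C\rho r^{7/4}$. Since $r\leq2r_{i+1}$, this proves (a$_{i+1}$) if $\rho$ is small, independently of $i$.

\emph{Proof of \textup{(b$_{i+1}$)}.} Keep $\rho$ fixed. Let $\phi$ be the distance function of $r_{i+1}^{-2}g_{1,\rho}$, and let $O=\Omega'\times\Omega$. The kernel $K^i$ is defined near $\ol O\cap\{\phi\geq2\}$. This set contains the part of $\p O$ where $x\in\p\Omega'$. On the rest of $\p O\cap\{\phi\geq1/4\}$ we use $K_\rho$ if $|y|=2$, and $K^\sharp$ if $|y|=1/2$.

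By Lemmas \ref{lem:tube} and \ref{lem:slide}, these data extend to $\ol O\cap\{\phi\geq1/4\}$. This contains the set in (b$_{i+1}$). The two required agreements persist by unique continuation.

This completes the induction. Since $r_i\to0$ for $|y|\geq5/6$, we have $P_{1,\rho}=P_{2,\rho}$ near $y=-\e$. Hence $P_1=P_2$ near $0$. \qed

\section{Proof of Theorem \ref{thm:lin}}\label{sec:lin}

\subsection{Step 1: Matching solutions}
Fix a point of $\Gamma$, and make the normalizations of Lemma \ref{lem:bdry} near it. We may then attach the same cap to $M_1$ and $M_2$ along a ball $\Gamma_0$ about this point, with the same extension of the operators. Call the resulting manifolds $\widehat M_\beta$, and fix a ball $\omega$ compactly contained in the open cap.

A \emph{pair} $(u,\tilde u)$ consists of the solutions of $P_1u=s$ and $P_2\tilde u=s$ with zero boundary values, for a common $s\in C_c^\infty(\omega)$. Every pair agrees in the cap. Indeed, let $f=u|_{\p M_1}$. The function equal to $u$ in the cap and to $v_2^f$ in $M_2$ has matching Cauchy data on $\Gamma_0$. It therefore solves the problem that defines $\tilde u$.

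Consider local diffeomorphisms $F$ from $\widehat M_1^\circ$ to $\widehat M_2^\circ$, covered by bundle isomorphisms $\Phi$, such that
\begin{equation}\label{eq:match}
 \tilde u\circ F=\Phi u\quad\text{for all pairs}.
\end{equation}
By Lemma \ref{lem:runge}, values at distinct points can be prescribed independently. So \eqref{eq:match} determines $F(x)$ and $\Phi(x)$, and the local maps glue to an injective map. Let $W$ be the component of its domain that contains the open cap, where $F$ and $\Phi$ are the identity.

On $W\setminus\ol\omega$, the pullback of $P_2$ annihilates every $2$-jet that $P_1$ annihilates, again by Lemma \ref{lem:runge}. So it equals $\lambda P_1$ for a matrix function $\lambda$. Comparing principal symbols shows that $\lambda$ is a positive scalar and that $F$ is conformal.

After this identification, including the factor $\lambda$, the two Dirichlet Green kernels are fundamental solutions of the same operator on $W$. Their difference is a bisolution that vanishes on $\omega\times\omega$. Hence they agree on $W\times W$.

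\subsection{Step 2: Continuation across the boundary of $W$}
Suppose that $W\neq\widehat M_1^\circ$. Then there is a coordinate ball $B\subset W$ with a point $p\in\p B\cap\p W$ in $\widehat M_1^\circ$. Choose $x_k\in B$ with $x_k\to p$ and $F(x_k)\to q\in\widehat M_2$.

Choose $m$ pairs, forming the columns of $(\mathbf u,\tilde{\mathbf u})$, such that $\mathbf u(p)$ is invertible. We also require $\tilde{\mathbf u}(q)$ to be invertible if $q$ is interior, and $\p_\nu\tilde{\mathbf u}(q)$ otherwise. By Lemma \ref{lem:runge}, each requirement is the nonvanishing of a nonzero polynomial in the sources, so both can be met.

For any pair, the quotients $v=\mathbf u^{-1}u$ and $\tilde v=\tilde{\mathbf u}^{-1}\tilde u$ are smooth near $p$ and $q$, and $v=\tilde v\circ F$ near $x_k$. Some pair has $dv(p)\neq0$, and some pair has $d\tilde v(q)\neq0$. So the dilation factors of the conformal maps $dF(x_k)$ are bounded above and below. Along a subsequence, $dF(x_k)$ tends to an invertible map $J$, and
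\begin{equation}\label{eq:limit}
 v(p)=\tilde v(q),\qquad dv(p)=d\tilde v(q)J .
\end{equation}

If $q$ were a boundary point, the equation $P_2(\tilde{\mathbf u}\tilde v)=0$ at $q$ would read $2\,\p_\nu\tilde{\mathbf u}\,\p_\nu\tilde v=0$. Then $\p_\nu\tilde v(q)=0$ for all pairs. This contradicts \eqref{eq:limit}, because $dv(p)$ is arbitrary. So $q$ is interior. Nor is $q$ in the cap, since otherwise \eqref{eq:limit} would relate the values of $u$ at two distinct points.

Use $\mathbf u$ and $\tilde{\mathbf u}$ as frames near $p$ and $q$. Both operators then annihilate constants. Choose finitely many pairs, forming the columns of $(V,\tilde V)$, so that $V$ has the spanning property in (B) near $p$. Choose smooth $c^j$ satisfying the first two identities in \eqref{eq:cj}. Consider the $n$ equations
\[
 \tr\big(\tilde V(y)c^j(x)\big)=0,\qquad j=1,\dots,n .
\]
By \eqref{eq:limit} they hold at $(p,q)$, where their Jacobian in $y$ is $mJ^{-1}$. They therefore define a smooth map $y=\widehat F(x)$ near $p$.

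The equations are also solved by $y=F(x)$ whenever $(x,F(x))$ is near $(p,q)$. Hence the set $\{F=\widehat F\}$ is open and closed in the intersection of $B$ with a small ball about $p$. It contains $x_k$ for large $k$, so it is the whole intersection. In particular $d\widehat F(p)=J$.

Identify the neighborhoods of $p$ and $q$ by $\widehat F$. Multiply $P_2$ by the positive function that makes $h$ trace free. Make an affine change of coordinates so that $p=0$ and $g_1(0)=I$, and replace $B$ by a smaller round ball tangent at $0$. Now (A) and (B) hold.

For (C), let $G_\beta(y,x)$ be the kernel of $P_\beta^{-1}$ in these coordinates. Put $K(x,y)=G_1(y,x)$ if $y\in B$, and $K(x,y)=G_2(y,x)$ if $x\in B$. The two definitions are consistent by Step 1. The bound in (C) holds because $P_\beta^{-1}$ is pseudodifferential of order $-2$ in the interior.

Proposition \ref{prop:local} gives $P_1=P_2$ near $p$. By unique continuation, all pairs agree near $p$. Thus $p\in W$, which is a contradiction.

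\subsection{Step 3: Conclusion}
We have shown that $W=\widehat M_1^\circ$. Exchanging the two manifolds gives the inverse of $F$. So $F$ restricts to a diffeomorphism $M_1^\circ\cup\Gamma_0\to M_2^\circ\cup\Gamma_0$.

For $f\in C_c^\infty(\Gamma;E)$, the section $\Phi^{-1}v_2^f\circ F-v_1^f$ is annihilated by $P_1$ and has zero Cauchy data on $\Gamma_0$. This gives \eqref{eq:morph}. By Lemma \ref{lem:runge} b), \eqref{eq:morph} determines $F$ and $\Phi$ on $M_1^\circ$. They therefore do not depend on the point of $\Gamma$ chosen in Step 1. Hence they extend smoothly, as the identity, to all of $\Gamma$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
We write $\Sigma_\beta'=\Sigma_\beta^\circ\cup\Gamma$. Smoothness in $f$ always refers to finite dimensional affine slices of $U_\delta$.

\subsection{Step 1: First linearization}
By Lemma \ref{lem:data} and Theorem \ref{thm:lin}, each $f\in U_\delta$ gives a conformal diffeomorphism $F_f:(\Sigma_1',\gamma_1^f)\to(\Sigma_2',\gamma_2^f)$ and a bundle isomorphism $\Phi_f$. Both are the identity over $\Gamma$, and
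\begin{equation}\label{eq:jac}
 v_2\circ F_f=\Phi_fv_1,\qquad v_\beta=\p_\eps|_{\eps=0}\,u_\beta^{f+\eps\dot f},\quad\dot f\in C_c^\infty(\Gamma;E).
\end{equation}

We claim that $F_f(x)$ is continuous in $(x,f)$. Otherwise there are $(x_k,f_k)\to(x,f)$ with
\[
 y_k=F_{f_k}(x_k)\to q\in\Sigma_2,\qquad q\neq F_f(x).
\]
Since all the maps fix $\Gamma$, the points $y_k$ are interior for large $k$. If $q\in\p\Sigma_2$, we use only data $\dot f$ that vanish near $q$.

By Lemma \ref{lem:runge} there is $\dot f$ with $v_2(F_f(x))=0$, such that $v_2(q)\neq0$ if $q$ is interior and $\p_\nu v_2(q)\neq0$ otherwise. Then $v_1(x)=0$. The map $\dot f\mapsto v_1(x)$ is onto. So there are $\dot f_k\to\dot f$, in a finite dimensional space, whose linearized solutions at $f_k$ satisfy $v_{1,k}(x_k)=0$. By \eqref{eq:jac}, $v_{2,k}(y_k)=0$. Letting $k\to\infty$ contradicts the choice of $\dot f$.

Smoothness follows. Near a given point choose $m$ solutions forming a frame $\mathbf v_1$. By Lemma \ref{lem:runge}, suitable components of $n$ quotients $\mathbf v_1^{-1}v_1$ form coordinates $z_{1,f}$. The corresponding functions $z_{2,f}$ satisfy $z_{2,f}\circ F_f=z_{1,f}$, so they are coordinates too. By continuity we have locally
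\[
 F_f=z_{2,f}^{-1}\circ z_{1,f},\qquad\Phi_f=(\mathbf v_2\circ F_f)\mathbf v_1^{-1}.
\]
Both are smooth in $(x,f)$, up to $\Gamma$.

\subsection{Step 2: Second linearization}
Fix $f$. To the solution $v=v_1$ with boundary value $\dot f$ we associate the vector field
\[
 X[v]=(dF_f)^{-1}\,\p_\eps|_{\eps=0}F_{f+\eps\dot f}
\]
on $\Sigma_1'$. It is linear in $v$ and vanishes on $\Gamma$.

\begin{lemma}\label{lem:point}
If $v(x)=0$, then $X[v](x)=0$.
\end{lemma}
\begin{proof}
Consider the data $f+\eps_1f_1+\eps_2f_2$. Let $v_\beta^j$ and $w_\beta^{jk}$ be the first and second derivatives of the solutions at $\eps=0$. Differentiating \eqref{eq:jac} in local trivializations gives
\[
 w_2^{jk}\circ F+dv_2^j(\p_{\eps_k}F)=(\p_{\eps_k}\Phi)v_1^j+\Phi w_1^{jk}.
\]
The terms $w_\beta^{jk}$ are symmetric in $j,k$. Hence, at a common zero of $v_1^1$ and $v_1^2$,
\[
 dv_1^1(X[v_1^2])=dv_1^2(X[v_1^1]).
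\]
The gradient of $v_1^2$ is arbitrary there. So $X[v](x)=0$ whenever the $1$-jet of $v$ vanishes at $x$. Since finitely many solutions span the $1$-jets locally,
\[
 X[v]=a(\nabla v)+a_0v
\]
with smooth bundle maps $a$ and $a_0$ that vanish over $\Gamma$. We must show that $a=0$.

The variation of the induced metric is $\dot\gamma_\beta=\mathcal L_{v_\beta^\top}\gamma_\beta-2\langle\mathrm{II}_\beta,v_\beta^\perp\rangle$, where $\mathcal L$ is now the Lie derivative. Put
\[
 X'=X[v]+F_f^*v_2^\top-v_1^\top .
\]
By \eqref{eq:jac}, $X'$ has the same first order part $a$ as $X$. Differentiating the conformality of $F_f$ shows that
\begin{equation}\label{eq:ck}
 \text{the trace free part of }\mathcal L_{X'}\gamma_1\text{ vanishes at every zero of }v .
\end{equation}
By linearity we may use complex valued solutions.

Let $n\geq3$, and let $x$ be interior. Take $v$ with zero $1$-jet at $x$ and Hessian $\zeta\otimes\zeta\otimes s$, where $\zeta$ is a complex null covector and $s\in E_x$. This is allowed by Lemma \ref{lem:runge}. By \eqref{eq:ck}, the symmetric product of $\zeta$ and $a(\zeta\otimes s)$ is a multiple of the metric. Its rank is at most two, so it is zero. Null covectors span, and hence $a=0$.

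Let $n=2$. In an isothermal coordinate $z$, the $\p_z$-component of $X'$ and the linearized equation have the form
\[
 \xi=a'v_z+a''v_{\bar z}+a'''v,\qquad v_{z\bar z}=Bv_z+\ol Bv_{\bar z}+Cv,
\]
with row vectors $a',a'',a'''$. Condition \eqref{eq:ck} says that $\p_{\bar z}\xi=0$ at the zeros of $v$. There $v_z$, $v_{\bar z}$ and $v_{\bar z\bar z}$ can be chosen freely. The coefficient of $v_{\bar z\bar z}$ gives $a''=0$. The coefficient of $v_z$ then gives
\[
 \p_{\bar z}a'+a'B=0 .
\]
Since $a'=0$ on $\Gamma$, its full gradient vanishes there. Applying $\p_z$ gives an equation of Laplace type for $a'$. Unique continuation from $\Gamma$, chart by chart, shows that $a=0$.
\end{proof}

\subsection{Step 3: The ambient metric}
Fix $x_0\in\Sigma_1'$. Let $f$ range near $0$ in a finite dimensional space whose linearized solutions realize all $1$-jets at $x_0$. Consider the maps
\[
 \iota(x,f)=(x,u_1^f(x))\in E_1,\qquad
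 \Xi(x,f)=\big(F_f(x),u_2^f(F_f(x))\big)\in E_2 .
\]
The first is a submersion near $(x_0,0)$. The kernel of $d\iota$ consists of the vectors $(0,\dot f)$ with $v_1(x)=0$. By Lemma \ref{lem:point} and \eqref{eq:jac}, $d\Xi$ vanishes on this kernel. Hence $\Xi=J\circ\iota$ for a smooth map $J$ defined near $x_0$ in $E_1$. On the zero section, $dJ$ is block triangular with diagonal blocks $dF_0$ and $\Phi_0$. So $J$ is a local diffeomorphism.

The map $J$ takes each of our minimal graphs conformally to a minimal graph. At every point near $x_0$, the tangent planes of these graphs fill an open set of $n$-planes. The ratio $J^*\ol g_2(\xi,\xi)/\ol g_1(\xi,\xi)$ is constant on each such plane. Since $n\geq2$, those of the planes that contain a fixed vector of one of them sweep out an open set of vectors. Therefore $J^*\ol g_2=e^{2\sigma}\ol g_1$ for a smooth function $\sigma$.

Under this conformal change, a mean curvature vector $H$ becomes $e^{-2\sigma}(H-n(\nabla\sigma)^\perp)$. Our graphs are minimal for both metrics. So $\nabla\sigma$ lies in an open set of $n$-planes, which forces $\nabla\sigma=0$.

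Thus $J$ is a homothety taking $\Sigma_1$ to $\Sigma_2$. It takes normal geodesics to normal geodesics, so in Fermi coordinates
\[
 J(x,s)=(F_0(x),\Phi_0(x)s).
\]
The local maps $J$ are therefore restrictions of the single bundle map $\Phi=\Phi_0$, and $\sigma$ is constant along $\Sigma_1'$. Over $\Gamma$, $\Phi$ is an isometry of the fibers. Hence $\sigma=0$, and $\Phi^*\ol g_2=\ol g_1$ near $\Sigma_1'$.

It remains to extend $F=F_0$ and $\Phi$ to the rest of the boundary. The isometry $F$ of the interiors extends to their metric completions and preserves the distance to the boundary. In boundary normal coordinates it therefore has the form $(x',t)\mapsto(F'(x'),t)$, with $F'$ a diffeomorphism. So it is smooth up to $\p\Sigma_1$. The map $\Phi$ preserves the normal connections, and it extends smoothly by parallel transport in $t$. \qed

\subsection{Proof of Corollary \ref{cor:ext}}
Theorem \ref{thm:main} gives isometries $F^t:\Sigma_1^t\to\Sigma_2^t$, which extend to local isometries $J^t$ of the ambient spaces near $(\Sigma_1^t)^\circ$. The map $F^t$ fixes the inward normal geodesics from $\Gamma^t$ as long as they stay in $\mathcal O$. The bundle map commutes with parallel transport along them. Hence $J^t$ is the identity near the interior points of short geodesics of this kind.

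Fix $t$ and $x\in(\Sigma_1^t)^\circ$, and join $x$ to such a point by a path in $(\Sigma_1^t)^\circ$. Any $x'\in\Sigma_1^{t'}$ close to $x$ is joined, by a nearby path in its own leaf, to a point near which $J^t=J^{t'}=\mathrm{Id}$. Both maps are defined along this path. Local isometries that agree near one point of a path agree along it, so $F^{t'}(x')=J^t(x')$. The bijection formed by the maps $F^t$ thus coincides locally with an isometry. \qed

\appendix
\section{Boundary determination}
The following is the symbol argument of Lee and Uhlmann \cite{LU}, adapted to our gauge freedom.

\begin{lemma}\label{lem:bdry}
Assume \eqref{eq:NN}. Near any point of $\Gamma$ one can multiply $P_\beta$ by positive functions, and extend common coordinates and a common frame from $\Gamma$ to collars $\{t\geq0\}$, so that the following hold there. The coefficients of $P_1$ and $P_2$ agree to infinite order at $t=0$, and $\p_tv_1^f=\p_tv_2^f$ at $t=0$ for all $f\in C_c^\infty(\Gamma;E)$.
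\end{lemma}
\begin{proof}
The permitted changes preserve the form of \eqref{eq:NN}. The operator $\mathcal N_\beta$ is pseudodifferential with principal symbol $|\xi|_{g_\beta}I$. Separating even and odd principal parts in \eqref{eq:NN} shows that $\mathcal D$ has order zero, that $\mathcal T$ is a positive scalar, and that the boundary metrics are conformal. After rescaling $P_2$, the boundary metrics are equal and $\mathcal N_2-\mathcal N_1$ is multiplication by a matrix function. This remains true under the changes below.

Write each metric in boundary normal coordinates, and let $a(x',t)$ be the inverse of its tangential part. For $j\geq1$, multiplying the metric by $1+c(x')t^j$ changes $\log\det a$, in the new normal coordinates, by $-(n-1)ct^j+O(t^{j+1})$. By induction and Borel's lemma we arrange that $\p_t\det a=O(t^\infty)$. We remove the first order term in $\p_t$ by a change of frame, which solves an ordinary differential equation in $t$ with initial value $I$. Then
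\[
 P_\beta=\p_t^2+Q_\beta(t),\qquad Q_\beta=a_\beta^{kl}\p_k\p_l+B_\beta^k\p_k+C_\beta,
\]
where $Q_\beta$ contains only tangential derivatives.

The usual factorization gives families $\mathcal N_\beta(t)$, equal to the DN maps at $t=0$, with $\mathcal N_\beta^2-\p_t\mathcal N_\beta+Q_\beta=0$. Both statements hold modulo smoothing operators. Denoting differences by $\delta$, we get
\[
 \mathcal N_2\,\delta\mathcal N+\delta\mathcal N\,\mathcal N_1-\p_t\delta\mathcal N=-\delta Q .
\]
Give a Taylor term $t^l\sigma(x',\xi)$ of a symbol the weight $d-l$ if $\sigma$ is homogeneous of degree $d$. On the terms of top weight, the left side acts as $2|\xi|-\p_t$. This is invertible on polynomials in $t$.

Suppose that $\delta a=O(t^j)$, $\delta B=O(t^{j-1})$ and $\delta C=O(t^{j-2})$, as is the case for $j=1$. Then $\delta Q$ has weight at most $2-j$, so $\delta\mathcal N$ has weight at most $1-j$. Its symbol of degree $1-j$ at $t=0$ is
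\[
 \frac{\p_t^j\delta a(\xi,\xi)}{(2|\xi|)^{j+1}}\,I-\frac{i\,\p_t^{j-1}\delta B^k\xi_k}{(2|\xi|)^j}-\frac{\p_t^{j-2}\delta C}{(2|\xi|)^{j-1}},
\]
where the last term is absent for $j=1$. This symbol is independent of $\xi$ if $j=1$, and it is zero if $j\geq2$.

The odd part gives $\p_t^{j-1}\delta B=0$ at $t=0$. The even part shows that $\p_t^j\delta a$ is a multiple of $a$ there. It is also trace free, by the normalization of the determinants, so it vanishes. For $j\geq2$ it follows that $\p_t^{j-2}\delta C=0$. For $j=1$ it follows that $\mathcal N_1=\mathcal N_2$ near the point. Induction on $j$ completes the proof.
\end{proof}

\end{document}
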